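\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Chat{{\hat{\C}}}
\newcommand\cP{\mathcal{P}}
\newcommand\cM{\mathcal{M}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\Conf{\operatorname{Conf}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\Def{\operatorname{Def}}
\newcommand\Teich{\operatorname{Teich}}
\newcommand\Per{\operatorname{Per}}
\newcommand\Rat{\operatorname{Rat}}
\newcommand\dbar{\bar\partial}
\newcommand\cl{\overline}

\begin{document}

\title{Polynomials with periodic critical orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the algebraic varieties of degree $d$ polynomials on which some of the critical points are periodic. Our main result is that every such variety of positive dimension is irreducible, whatever the degree, the number of cycles, their periods, and the multiplicities of the critical points. Milnor asked this question for cubic polynomials, and that case was settled by Arfeux and Kiwi. We also show that the corresponding deformation spaces of Epstein are contractible, and that the locus $\Per_n(0)$ of rational maps is irreducible in every degree $d\geq 3$. The proof rests on a contraction which corrects families of model polynomials, with distinct markings of domain and range, to families of dynamical systems.
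\end{abstract}


\maketitle

\section{Introduction}

Let $\cP_d\simeq\C^{d-1}$ be the space of monic and centered polynomials of degree $d\geq 2$. The moduli space $\cM_d$ is its quotient by a cyclic group of order $d-1$. The dynamically meaningful subsets of these spaces are obtained by prescribing the behavior of critical orbits, and the first global question about such a subset is whether it is connected.

For conditions on the escaping dynamics, DeMarco and Pilgrim \cite{DP} proved that the polynomials with a given basin of infinity form a connected subset of $\cM_d$, and that the shift locus is connected. Their method is to replace parts of a polynomial by model branched covers, and then to move the critical values of the models. In this paper we treat conditions of the opposite kind, which require critical points to be periodic. The resulting loci are algebraic, and the question becomes whether they are irreducible.

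\subsection{Irreducible varieties.}
A {\em periodic portrait} $\Pi$ of degree $d$ consists of nonempty finite sets $A\subset B$, a permutation $F$ of $A$, and multiplicities $\nu:B\to\{0,1,2,\ldots\}$ with sum $d-1$. We require that $\nu>0$ at some point of each cycle of $F$, and at every point of $B\setminus A$. The $r=|B\setminus A|$ elements of $B\setminus A$ label the {\em free} critical points. Let $\cV(\Pi)$ be the set of pairs $(f,x)\in\cP_d\times\C^B$ such that
$$f'(z)=d\prod_{b\in B}(z-x_b)^{\nu(b)},\qquad f(x_a)=x_{F(a)}\quad(a\in A),$$
and such that the points $x_a$, $a\in A$, are distinct. Our main result is

\begin{theorem}\label{main}
For every periodic portrait $\Pi$ with $r\geq1$, the set $\cV(\Pi)$ is an irreducible algebraic variety of dimension $r$. Furthermore, every pure braid on the marked periodic points is traced by a loop in $\cV(\Pi)$.
\end{theorem}

The hypothesis $r\geq 1$ cannot be removed. When $r=0$ the set $\cV(\Pi)$ is finite, and already for $z^2+c$ it may have arbitrarily many points. The theorem allows several critical points on one cycle, and critical points of any order, whether periodic or free. Its simplest instance is the following.

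\begin{cor}\label{cycles}
Let $1\leq m\leq d-2$, and let $n_1,\ldots,n_m$ be positive integers. Among polynomials of degree $d$ with marked critical points $c_1,\ldots,c_{d-1}$, the locus where $c_1,\ldots,c_m$ lie on distinct cycles of exact periods $n_1,\ldots,n_m$ is irreducible. So is its image in $\cM_d$.
\end{cor}

For $d=3$ these are the curves $\mathcal S_n$ of Milnor \cite{Milnor:cubic}, who asked whether they are irreducible. Arfeux and Kiwi \cite{AK} proved that they are. We do not use their result, and so obtain a new proof of it.

Let $\Rat_d$ be the space of rational maps of degree $d$, and let $\Per_n(0)$ be the set of maps having a critical point of exact period $n$. Restriction to polynomials gives

\begin{cor}\label{rational}
The hypersurface $\Per_n(0)\subset\Rat_d$ is irreducible for all $d\geq3$ and $n\geq1$.
\end{cor}

\subsection{Deformation spaces.}
Let $f$ be a polynomial. Let $A\subset B$ be finite subsets of $\C$ such that $f(A)\subset B$ and $B$ contains the critical values of $f$, with $|A|\geq2$. There are two natural maps
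$$\Teich(\Chat,B\cup\{\infty\})\longrightarrow\Teich(\Chat,A\cup\{\infty\}).$$
One pulls a complex structure back by $f$, and the other forgets the points of $B\setminus A$. The set on which they agree is Epstein's deformation space $\Def_A^B(f)$; see \cite{Epstein, HK}. For quadratic rational maps, spaces of this kind can be disconnected \cite{HK} and can fail to be contractible \cite{FKS}. In our setting neither pathology occurs.

\begin{theorem}\label{def}
If $f$ is a polynomial and $A$ is a union of superattracting cycles, then $\Def_A^B(f)$ is contractible.
\end{theorem}

When $A=B$, this is Thurston's rigidity theorem for $f$.

\subsection{Models and sketch proof of Theorem \ref{main}.}
A {\em model} is a polynomial $p$ with one marking $x$ of its domain and another marking $y$ of its range, related by $p(x_a)=y_{F(a)}$. Models form a covering space $\cW$ of a configuration space. The two markings define maps $\sigma,\tau$ from $\cW$ to the space of configurations of $A$, and the locus $\{\sigma=\tau\}$ is a dense open subset of $\cV(\Pi)$. We wish to join two points of this locus.

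The first step is topological. We show that $(\sigma,\tau)$ maps $\pi_1(\cW)$ onto the product of two pure braid groups. This is where a free critical point is needed. It follows that our two points are joined by a path of models along which $\sigma$ and $\tau$ trace homotopic paths.

The second step is analytic. The homotopy provides, for each model on the path, a motion from its range marking to its domain marking. We move the range marking along this motion and let the free critical values be carried along. The domain marking then moves too, but by a smaller amount, and we repeat. Each step is a contraction, uniformly so as long as the marked points stay apart. They do stay apart, because each cycle contains a critical point. In the limit we obtain a path in $\cV(\Pi)$.

\subsection{Earlier work and other remarks.}
The curves $\cV(\Pi)$ with $r=1$ are the essential case of Theorem \ref{main}, since they cannot be specialized to a smaller family of positive dimension. They are basic examples of the special curves of \cite{BD, FG}. Moduli spaces for general portraits are studied in \cite{DS}. We know of no earlier irreducibility theorem for several critical cycles of arbitrary periods.

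The strategy of comparing a parameter curve with a space of topological branched covers is due to Rees \cite{Rees}. A connectedness theorem on the topological side, for covers with two critical points, was proved by Bartholdi \cite{Bartholdi}. The contraction we use is a version of Thurston's pullback \cite{DH}, and our coordinates on models are those of Koch \cite{Koch}. The idea of gaining contraction from a region near an attractor, where the complex structure is left unchanged, appears in \cite{CT, ZJ}. Repeated lifting of paths is the homotopy shadowing of Ishii and Smillie \cite{IS}. Lemma \ref{separation} is a quantitative form of the Berstein--Levy theorem \cite{Levy}, and Lemma \ref{smooth} is a case of Epstein's transversality theorem \cite{Epstein}.

Two related problems are not settled here. One is the irreducibility of the cubic curves with a strictly preperiodic critical point, for which see \cite{BEK}. The other is Corollary \ref{rational} in degree $2$, a question going back to \cite{Milnor:quadratic}. In both settings marked points can collide under pullback, so the analogue of Lemma \ref{separation} fails.

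\subsection{Outline.}
Section 2 contains estimates for polynomials and a norm on configuration spaces. In section 3 we define spaces of models and prove the contraction, and in section 4 we use it to correct families of models. Section 5 treats the braids traced by models. The theorems are proved in section 6.

\bigskip\section{Spaces of polynomials}

We write $D_R=\{|z|<R\}$. For a finite set $S$, let $\Conf_S\subset\C^S$ be the space of injections $S\to\C$, and let $\Conf_S(R)$ be the subspace of those with values in $D_R$. The fundamental group of $\Conf_S$ is the pure braid group $P_S$. It is generated by {\em meridians}, that is, by conjugates of small loops around the diagonal hyperplanes of $\C^S$. The universal cover of $\Conf_S$ is contractible \cite{FN}.

\subsection{Critical values.}
The first lemma is a form of the estimate used in \cite[Lemma 2.1]{DP}.

\begin{lemma}\label{location}
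If the critical values of $p\in\cP_d$ lie in $\cl D_R$, then $p^{-1}(\cl D_R)\subset\cl D_\rho$, where $\rho=2R^{1/d}$.
\end{lemma}

\begin{proof}
There is a univalent map $\psi$ on $\{|w|>R^{1/d}\}$, tangent to the identity at infinity, with $p(\psi(w))=w^d$. Its image is the complement of $p^{-1}(\cl D_R)$. Since $p$ is centered, $\psi(w)=w+O(1/w)$. A univalent map of this form omits only values of modulus at most $2R^{1/d}$ \cite[\S1.2]{Pommerenke}.
\end{proof}

\begin{lemma}\label{variation}
Let $p_t$ be a holomorphic family of polynomials. Let $c_t$ be a point, moving holomorphically, at which $p_t$ has constant local degree, and put $v_t=p_t(c_t)$. Write $p=p_0$ and $c=c_0$, and let dots denote derivatives at $t=0$. Then $(\dot v-\dot p)/p'$ is holomorphic near $c$, and its value at $c$ is $\dot c$.
\end{lemma}

\begin{proof}
Write $p_t(z)=v_t+(z-c_t)^ku_t(z)$ with $u_0(c)\neq0$. Differentiating gives $\dot v-\dot p=\dot c\,p'+O((z-c)^k)$, and $p'$ vanishes to order exactly $k-1$ at $c$.
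\end{proof}

\subsection{Separation of marked points.}
Fix a permutation $F$ of a set $A$ with $N$ elements, and a subset $A_0\subset A$ which meets every cycle of $F$. For $x\in\Conf_A$, let $s(x)$ be the minimum of $1$ and the distances $|x_a-x_{a'}|$, $a\neq a'$.

\begin{lemma}\label{separation}
Let $R\geq1$ and $L=d^2(2R)^d$. For $m\geq0$, let $x^m:A\to\cl D_R$ be injective, and let $p_m\in\cP_d$ have all its critical points in $\cl D_R$. Suppose that
$$p_m(x_a^{m+1})=x^m_{F(a)}\quad(a\in A),\qquad p_m'(x_a^{m+1})=0\quad(a\in A_0).$$
Then $s(x^m)\geq L^{-3N}s(x^0)$ for all $m$. If $x^m=x$ is independent of $m$, then $s(x)\geq L^{-2N}$.
\end{lemma}

\begin{proof}
On $\cl D_R$ we have $|p_m'|,|p_m''|\leq L$. So if two marked points are at distance $\delta$, their images are at distance at most $L\delta$. If one of the two is labelled by $A_0$, their images are at distance at most $L\delta^2$. The images are distinct because $F$ is injective. In any $N$ consecutive steps, the label of each point visits $A_0$. Writing $s_m=s(x^m)$, we obtain
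$$s_m\leq Ls_{m+1},\qquad s_m\leq L^{2N}s_{m+N}^2.$$
The second inequality proves the last assertion, and it gives $s_{m+N}\geq\min\{s_m,L^{-2N}\}$. Combining this with the first, $s_m\geq L^{-N}\min\{s_0,L^{-2N}\}\geq L^{-3N}s_0$.
\end{proof}

\subsection{A norm on configurations.}
Let $\xi:\C\to\C$ be smooth and tend to zero at infinity, with $\dbar\xi$ supported in $\cl D_R$. Then
$$\xi(z)=\frac1\pi\iint\frac{\dbar\xi(u)}{z-u}\,dA(u).$$
This formula yields the standard estimates
\begin{equation}\label{cauchy}
|\xi(z)|\leq2R\,\|\dbar\xi\|_\infty,\qquad
|\xi(z)-\xi(z')|\leq C\,\delta\log(8R/\delta)\,\|\dbar\xi\|_\infty .
\end{equation}
The first holds on all of $\C$. In the second, $z,z'\in\cl D_R$, $\delta=|z-z'|$, and $C$ is an absolute constant.

For $y\in\Conf_S(R)$ and a tangent vector $u\in\C^S$ at $y$, define
$$\|u\|=\inf\{\|\dbar\xi\|_\infty:\ \xi\in C_c^\infty(D_R),\ \xi(y_b)=u_b\mbox{ for all }b\in S\}.$$

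\begin{lemma}\label{norm}
\begin{enumerate}
\item This is a norm, depending continuously on $y$, and $\max|u_b|\leq2R\|u\|$.
\item The infimum is unchanged if $\xi$ is required to be constant near each $y_b$.
\item Paths of uniformly bounded length which start in a compact subset of $\Conf_S(R)$ remain in a compact subset of $\Conf_S(R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inequality follows from (\ref{cauchy}), and it shows that the evident seminorm is a norm. Choose bump functions $\beta_b$ equal to $1$ near $y_b$ and to $0$ near the other points. If $\xi$ represents $u$ at $y$, and $y'$ is near $y$, then $\xi+\sum_b(u_b-\xi(y_b'))\beta_b$ represents $u$ at $y'$. By (\ref{cauchy}), this changes $\|\dbar\xi\|_\infty$ by a factor at most $1+o(1)$ as $y'\to y$. The same holds with $y$ and $y'$ exchanged.

(2) In a small disk about $y_b$, replace $\xi$ by $u_b+\psi\cdot(\xi-u_b)$. Here $0\leq\psi\leq1$, the function $\psi$ is $0$ near $y_b$ and $1$ near the boundary of the disk, and $|\nabla\psi(z)|\leq\epsilon/|z-y_b|$. Such cutoffs exist for every $\epsilon>0$. They increase $\|\dbar\xi\|_\infty$ by $O(\epsilon)$.

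(3) Let $\delta$ be the distance between two of the points, or between one of them and $\partial D_R$. The fields $\xi$ vanish on $\partial D_R$, so (\ref{cauchy}) gives $|\dot\delta|\leq C\delta\log(8R/\delta)\|\dot y\|$. Hence $\log\log(8R/\delta)$ changes by at most $C$ times the length of the path.
\end{proof}

\bigskip\section{Spaces of models}

\subsection{Models.}
Let $A$, $F$, $A_0$ be as in \S2.2, and let $B\supset A$ be a finite set. A {\em space of models} is a covering space $\cW\to\Conf_B$, written $w\mapsto y$, together with holomorphic maps $w\mapsto p\in\cP_d$ and $w\mapsto x\in\C^A$, such that for every $w$:
\begin{itemize}
\item[(M1)] the critical values of $p$ lie in $y(B)$;
\item[(M2)] $p(x_a)=y_{F(a)}$ for $a\in A$;
\item[(M3)] $p'(x_a)=0$ for $a\in A_0$.
\end{itemize}
By (M2), $x$ is injective. By (M1), the set $p^{-1}(y(B))$ always has $d|B|-d+1$ points. These points therefore never collide, and they move holomorphically with constant local degrees.

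Define $\sigma,\tau:\cW\to\Conf_A$ by $\sigma(w)=x$ and $\tau(w)=y|A$, and put
$$\Fix(\cW)=\{w\in\cW:\sigma(w)=\tau(w)\}.$$

\subsection{Example: the models of a portrait.}\label{portrait models}
Let $\Pi$ be a periodic portrait. Put $A_0=\{a\in A:\nu(a)>0\}$, and extend $F$ to $B$ by the identity on $B\setminus A$. Let $\cX$ be the set of pairs $(p,x)\in\cP_d\times\C^B$ with $p'=d\prod_b(z-x_b)^{\nu(b)}$. The coordinates $(x,p(0))$ are subject only to the relation $\sum\nu(b)x_b=0$, so $\cX$ is a vector space of dimension $|B|$. Define a polynomial map
$$\Psi:\cX\to\C^B,\qquad(p,x)\mapsto y,\qquad y_{F(b)}=p(x_b).$$

\begin{lemma}\label{finite}
The map $\Psi$ is finite and surjective. It is a local biholomorphism at every point where $x:B\to\C$ is injective.
\end{lemma}

\begin{proof}
If $y$ is bounded, then $x$ is bounded by Lemma \ref{location}, and hence so is $p(0)$. Thus $\Psi$ is proper. A proper polynomial map between vector spaces of equal dimension is finite and surjective.

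Suppose that $x$ is injective and that a tangent vector has $\dot y=0$. By Lemma \ref{variation}, the rational function $-\dot p/p'$ has no finite poles and takes the value $\dot x_b$ at $x_b$. It vanishes at infinity because $\deg\dot p\leq d-2$. So $\dot p=0$ and $\dot x=0$.
\end{proof}

It follows that $\cW(\Pi)=\Psi^{-1}(\Conf_B)$ is a finite covering space of $\Conf_B$, and it is a space of models. It is connected, being Zariski open in $\cX$. Note that $\cV(\Pi)\subset\cX$ and
$$\Fix(\cW(\Pi))=\cV(\Pi)\cap\cW(\Pi).$$

\subsection{Example: the models of a polynomial.}\label{polynomial models}
Let $f\in\cP_d$ and $A\subset B\subset\C$ be as in Theorem \ref{def}. Put $F=f|A$, and let $A_0$ be the set of critical points in $A$. Let $\cW(f)$ be the universal cover of $\Conf_B$, based at the inclusion.

A point of $\cW(f)$ is represented by a compactly supported smooth isotopy $h_t$ of $\C$ with $h_0=\mathrm{id}$. By uniformization, there are unique continuous families of polynomials $p_t\in\cP_d$ and homeomorphisms $g_t$, with $g_0=\mathrm{id}$ and $h_t\circ f=p_t\circ g_t$. Put $p=p_1$ and $x=g_1|A$. This is the usual construction of Thurston's pullback map \cite{DH}. The pair $(p,x)$ depends only on the point of $\cW(f)$, and depends on it holomorphically. Thus $\cW(f)$ is a space of models.

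\subsection{Contraction.}
Let $\cW$ be any space of models. Fix $R\geq2^{10}$, so that $\rho=2R^{1/d}\leq R/16$. Let $\cW_R$ be the part of $\cW$ lying over $\Conf_B(R)$. Its tangent vectors are measured with the norm of $\Conf_B(R)$. By Lemma \ref{location}, both $\sigma$ and $\tau$ map $\cW_R$ into $\Conf_A(R)$. For $x\in\Conf_A(R)$ put
$$\theta(x)=\frac1{2N}\left(\frac{s(x)}{2R}\right)^{N-1}\in(0,1/2].$$

\begin{lemma}\label{contraction}
If $\dot w$ is a tangent vector at $w\in\cW_R$ and $x=\sigma(w)$, then
$$\|d\sigma(\dot w)\|\leq(1-\theta(x))\,\|\dot w\|.$$
\end{lemma}

\begin{proof}
Let $\dot y$, $\dot p$, $\dot x$ be the variations determined by $\dot w$. Choose $\xi\in C_c^\infty(D_R)$ equal to $\dot y_b$ near each $y_b$, and put $k=\|\dbar\xi\|_\infty$. By Lemma \ref{norm}(2), it suffices to show that $\|\dot x\|\leq(1-\theta)k$, where $\theta=\theta(x)$. Consider
$$\eta=\frac{\xi\circ p-\dot p}{p'}.$$
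By (M1) and Lemma \ref{variation}, $\eta$ is smooth on $\C$ and $\eta(x_a)=\dot x_a$ for $a\in A$. It tends to zero at infinity. Away from the critical points,
$$\dbar\eta=(\dbar\xi\circ p)\;\cl{p'}/p'.$$
So $|\dbar\eta|\leq k$, and $\dbar\eta$ is supported in $\cl D_\rho$. By (\ref{cauchy}), $|\eta|\leq2\rho k$ everywhere.

Let $\Lambda$ be the Lagrange polynomial of degree less than $N$ with $\Lambda(x_a)=\dot x_a$. On $D_R$ we have
$$|\Lambda|\leq N\left(\frac{2R}{s(x)}\right)^{N-1}2\rho k=\frac{\rho k}{\theta}.$$
Choose $\chi\in C_c^\infty(D_R)$ equal to $1$ on $D_{R/2}$, with $|\dbar\chi|\leq2/R$, and set
$$\zeta=\chi\cdot\big((1-\theta)\eta+\theta\Lambda\big).$$
Then $\zeta\in C_c^\infty(D_R)$ and $\zeta(x_a)=\dot x_a$. On $D_{R/2}$ we have $|\dbar\zeta|\leq(1-\theta)k$. Outside $D_{R/2}$ both $\eta$ and $\Lambda$ are holomorphic, so
$$|\dbar\zeta|\leq\frac2R\cdot3\rho k\leq\frac38k\leq(1-\theta)k.\qedhere$$
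\end{proof}

\bigskip\section{Correcting families of models}

Throughout this section $\cW$ is an arbitrary space of models.

\subsection{Carrying the free critical values.}
We first decide how the points labelled by $B\setminus A$ should move when the points labelled by $A$ do.

\begin{lemma}\label{lift}
Let $R\geq2^{10}$. There is a locally Lipschitz map $(w,u)\mapsto\ell(w,u)\in T_w\cW$, defined for $w\in\cW_R$ and $u\in\C^A$ and positively homogeneous in $u$, such that
$$d\tau(\ell)=u,\qquad\|\ell\|\leq2\|u\|,\qquad\|d\sigma(\ell)\|\leq\big(1-\tfrac12\theta(\sigma w)\big)\|u\|.$$
Here $u$ is regarded as a tangent vector at $\tau(w)$.
\end{lemma}

\begin{proof}
Fix $w$ and a Euclidean unit vector $u$, and write $\theta=\theta(\sigma w)$. Take a nearly optimal field $\xi$ representing $u$, and evaluate it at all points of $y(B)$. This gives a vector $\dot w$ with
\begin{equation}\label{nearly optimal}
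d\tau(\dot w)=u,\qquad\|\dot w\|<(1+\theta/2)\|u\|.
\end{equation}
Such a vector is specified by its coordinates in $\C^{B\setminus A}$. The set of coordinates satisfying (\ref{nearly optimal}) is convex. By continuity of the norms and of $\theta$, coordinates that satisfy it at $(w,u)$ also satisfy it nearby. A partition of unity therefore gives a smooth choice for all $w$ and all unit vectors $u$. Extend it by homogeneity. The last inequality follows from Lemma \ref{contraction}, since $(1-\theta)(1+\theta/2)\leq1-\theta/2$.
\end{proof}

\begin{lemma}\label{smooth}
The set $\Fix(\cW)$ is a complex submanifold of $\cW$ of dimension $|B|-|A|$.
\end{lemma}

\begin{proof}
Let $w\in\Fix(\cW)$, and choose $R$ with $w\in\cW_R$. Given $u_0\in\C^A$, define $u_{m+1}=d\sigma(\ell(w,u_m))$. Since $\sigma(w)=\tau(w)$, the norms $\|u_m\|$ decay geometrically. So $\dot w=\sum_m\ell(w,u_m)$ converges, and $(d\tau-d\sigma)(\dot w)=u_0$. Thus the holomorphic map $\tau-\sigma:\cW\to\C^A$ is a submersion at $w$.
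\end{proof}

\subsection{The correction.}

\begin{prop}\label{correction}
Let $w_\lambda\in\cW$ depend continuously on a point $\lambda$ of a compact metric space. Let $\gamma_\lambda:[0,1]\to\Conf_A$ be a continuous family of paths from $\tau(w_\lambda)$ to $\sigma(w_\lambda)$. After a homotopy of the paths $\gamma_\lambda$ relative to their endpoints, there is a continuous family of paths $\Gamma_\lambda:[0,\infty]\to\cW$, starting at $w_\lambda$, such that
\begin{equation}\label{shadow}
\tau\Gamma_\lambda(t)=\gamma_\lambda(t)\quad(0\leq t\leq1),\qquad
\tau\Gamma_\lambda(t+1)=\sigma\Gamma_\lambda(t)\quad(t\geq0).
\end{equation}
In particular, $\Gamma_\lambda(\infty)\in\Fix(\cW)$. If the given path $\gamma_\lambda$ is constant, then so is $\Gamma_\lambda$.
\end{prop}

\begin{proof}
Replace each $\gamma_\lambda$ by its Bernstein polynomial of a fixed high degree. This preserves endpoints, homotopy classes, and constant paths. It makes the family continuous in the $C^1$ topology. Choose $R\geq2^{10}$ so that all $w_\lambda$ lie in $\cW_R$ and all $\gamma_\lambda$ lie in $\Conf_A(R)$. We now omit $\lambda$ from the notation.

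Put $w_0=w$ and $\gamma_0=\gamma$. Suppose that $w_m\in\cW_R$ is given, together with a $C^1$ path $\gamma_m$ in $\Conf_A(R)$ from $\tau(w_m)$ to $\sigma(w_m)$. Solve the differential equation
$$\dot\Gamma_m(t)=\ell\big(\Gamma_m(t),\dot\gamma_m(t)\big),\qquad\Gamma_m(0)=w_m.$$
The solution satisfies $\tau\Gamma_m=\gamma_m$, and its speed is at most $2\|\dot\gamma_m\|$. By Lemma \ref{norm}, its projection to $\Conf_B(R)$ has a limit in $\Conf_B(R)$ at the end of any interval of existence. Since $\cW_R$ is a covering space, the solution exists on all of $[0,1]$. Put
$$w_{m+1}=\Gamma_m(1),\qquad\gamma_{m+1}=\sigma\Gamma_m.$$
Then $\gamma_{m+1}$ is a $C^1$ path in $\Conf_A(R)$. It runs from $\sigma(w_m)=\gamma_m(1)=\tau(w_{m+1})$ to $\sigma(w_{m+1})$, so the construction continues. By continuous dependence for differential equations, each $\Gamma_m$ and $\gamma_m$ varies continuously with $\lambda$ in the $C^1$ topology.

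Fix $t\in[0,1]$. The model $\Gamma_m(t)$ has domain marking $\gamma_{m+1}(t)$ and range marking $\gamma_m(t)$. By Lemma \ref{location}, the critical points of its polynomial lie in $D_R$. So Lemma \ref{separation} applies to the sequence $x^m=\gamma_m(t)$, and gives
$$s(\gamma_m(t))\geq L^{-3N}s(\gamma_0(t)).$$
By compactness, the right side has a positive lower bound independent of $t$ and $\lambda$. Lemma \ref{lift} therefore provides a constant $\kappa<1$, independent of $m$, $t$ and $\lambda$, with
$$\|\dot\gamma_{m+1}(t)\|\leq\kappa\,\|\dot\gamma_m(t)\|.$$

Define $\Gamma(m+t)=\Gamma_m(t)$ for $0\leq t\leq 1$. Then (\ref{shadow}) holds for finite times, and the length of $\Gamma|[m,\infty)$ is $O(\kappa^m)$, uniformly in $\lambda$. By Lemma \ref{norm}, the projections of the paths $\Gamma$ to $\Conf_B(R)$ lie in a fixed compact set and converge uniformly as $t\to\infty$. So they extend to a continuous family on $[0,\infty]$, and this family lifts to $\cW$. Finally, if $\gamma$ is constant, then so is every $\Gamma_m$, because $\ell(w,0)=0$.
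\end{proof}

\bigskip\section{The braids traced by models}

In this section $\Pi$ is a periodic portrait with $r\geq1$, and $\cW=\cW(\Pi)$. We use the notation of \S\ref{portrait models}, and we regard $\tau=y|A$ as a polynomial map on all of $\cX$. Our goal is

\begin{prop}\label{braids}
The homomorphism $(\sigma_*,\tau_*):\pi_1(\cW)\to P_A\times P_A$ is surjective.
\end{prop}

\subsection{Collisions in the range.}
Fix a label $e\in B\setminus A$. For distinct $a,a'\in A$, put $\delta=x_{a'}-x_a$. Integrating $p'$ along the segment from $x_a$ to $x_{a'}$ gives
\begin{equation}\label{factor}
y_{F(a')}-y_{F(a)}=\delta^{\nu(a)+\nu(a')+1}\,Q,
\end{equation}
where $Q$ is the polynomial function on $\cX$ defined by
$$Q=d\int_0^1t^{\nu(a)}(t-1)^{\nu(a')}\prod_{b\neq a,a'}(x_a+t\delta-x_b)^{\nu(b)}\,dt.$$
On the hyperplane $H=\{\delta=0\}$, the function $Q$ is a nonzero multiple of $\prod_{b\neq a,a'}(x_a-x_b)^{\nu(b)}$. So $Q$ does not vanish identically on $H$. Since $\nu(e)>0$, it does vanish on the codimension two subspace
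$$E=\{x_a=x_{a'}=x_e\}\subset H.$$
In particular, the hypersurface $\{Q=0\}$ is nonempty.

\begin{lemma}\label{collision}
Let $Z$ be an irreducible component of $\{Q=0\}$. At a generic point of $Z$, the marking $x:B\to\C$ is injective, the map $\Psi$ is a local biholomorphism, and $y_{F(a)}=y_{F(a')}$ is the only coincidence among the points $y_b$.
\end{lemma}

\begin{proof}
Since $\Psi$ is finite, $\Psi(Z)$ is a hypersurface. By (\ref{factor}), it is the whole hyperplane $\{y_{F(a)}=y_{F(a')}\}$. So at a generic point of $Z$ no other pair of the $y_b$ coincide, and hence no pair of the $x_b$ other than $x_a,x_{a'}$ can coincide. That pair is distinct as well, because $Z\neq H$. Now apply Lemma \ref{finite}.
\end{proof}

\begin{lemma}\label{target}
The homomorphism $\tau_*:\pi_1(\cW)\to P_A$ is surjective.
\end{lemma}

\begin{proof}
The group $\pi_1(\cW)$ has finite index in $P_B$, and $P_B$ surjects onto $P_A$. So the image of $\tau_*$ has finite index. Let $Y^\circ\to\Conf_A$ be the corresponding connected finite cover. By the Riemann existence theorem \cite{GR}, it extends to a finite map $Y\to\C^A$, where $Y$ is a normal irreducible affine variety.

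The map $\tau$ lifts to a map $\cW\to Y^\circ$. Regular functions on $Y$ pull back to functions which are locally bounded on $\cX$, so the lift extends to a holomorphic map $\hat\tau:\cX\to Y$. Since $\Psi$ is finite, so is
$$\big(\hat\tau,\ y|(B\setminus A)\big):\cX\to Y\times\C^r.$$
Both spaces are irreducible of dimension $|B|$, so this map is surjective.

We claim that $Y\to\C^A$ is unramified along every prime divisor $D$ lying over a diagonal $\Delta=\{y_{F(a)}=y_{F(a')}\}\subset\C^A$. By surjectivity, some component of the hypersurface $\tau^{-1}(\Delta)$ is mapped onto $D$ by $\hat\tau$. By (\ref{factor}), this component is either $H$ or a component of $\{Q=0\}$.

Suppose it is $H$. As $\Psi$ is finite, $\Psi(E)$ is the whole subspace $\{y_{F(a)}=y_{F(a')}=y_e\}$ of $\C^B$. Hence $\tau(E)=\Delta$, and so $\hat\tau(E)$ is dense in $D$. Choose a component $Z$ of $\{Q=0\}$ containing $E$. Since $Z$ is irreducible, $\hat\tau(Z)$ lies in a single prime divisor over $\Delta$. This divisor contains $\hat\tau(E)$, so it is $D$.

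In either case, some component $Z$ of $\{Q=0\}$ has dense image in $D$. By Lemma \ref{collision}, the function $y_{F(a')}-y_{F(a)}$ vanishes to first order along $Z$. This order is a multiple of its order along $D$, which is the ramification index. The claim follows.

Thus every meridian acts trivially on a fiber of $Y^\circ\to\Conf_A$. The meridians generate $P_A$ and $Y^\circ$ is connected, so the cover has degree one.
\end{proof}

\subsection{Proof of Proposition \ref{braids}.}
The relation $\sum\nu(b)x_b=0$ can be solved for $x_e$. So the subset of $\cX$ where $x|A$ is injective is a product $\Conf_A\times\C^r$, and $\sigma$ is the projection to the first factor. The space $\cW$ is the complement of a proper subvariety in this product. Hence $\sigma_*$ is surjective.

Let $K=\tau_*(\ker\sigma_*)$. By Lemma \ref{target}, $K$ is a normal subgroup of $P_A$. For each pair $a\neq a'$, take a small loop around a generic point of $\{Q=0\}$. By Lemma \ref{collision}, this loop lies in $\cW$, its image under $\sigma$ is contractible, and its image under $\tau$ is a meridian of $\{y_{F(a)}=y_{F(a')}\}$. Since $F$ is a permutation, $K$ contains a meridian of every diagonal. All meridians of a given diagonal are conjugate up to inversion, so $K=P_A$. Together with the surjectivity of $\sigma_*$, this proves the proposition. \qed

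\bigskip\section{Proof that $\cV(\Pi)$ is irreducible}

We keep the assumption $r\geq1$, and write $\cV=\cV(\Pi)$, $\cW=\cW(\Pi)$, and $\cV^\circ=\Fix(\cW)=\cV\cap\cW$.

\subsection{The generic part of $\cV$.}

\begin{lemma}\label{dense}
Every irreducible component of $\cV$ has dimension $r$ and meets $\cV^\circ$.
\end{lemma}

\begin{proof}
The set $\cV$ is defined by $|A|$ equations in a Zariski open subset of $\cX$. So each component has dimension at least $r$. Let $v:\cV\to\C^r$ record the free critical values.

We claim that $v$ is proper. Suppose that the free critical values of $(f,x)\in\cV$ lie in $\cl D_R$, where $R\geq4$. Put $R'=\max_{a\in A}|x_a|$. If $R'>R$, then all critical values and all the points $f(x_a)$ lie in $\cl D_{R'}$. Lemma \ref{location} then gives $R'\leq2\sqrt{R'}$, which is impossible. So $R'\leq R$, and Lemma \ref{location} gives
\begin{equation}\label{inside}
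|x_b|\leq2\sqrt R\qquad(b\in B).
\end{equation}
Thus $(f,x)$ is bounded in $\cX$. By the last assertion of Lemma \ref{separation}, $s(x|A)$ is bounded below in terms of $R$. This proves the claim.

The fibers of $v$ are compact analytic subsets of $\cX$, so they are finite. Hence each component of $\cV$ has dimension exactly $r$ and maps onto $\C^r$. In particular, it contains a point whose free critical values are distinct and all of modulus $R=5$. By (\ref{inside}), these values also differ from the points $x_a$. Such a point lies in $\cW$.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}
Apply Proposition \ref{correction} to any one model $w$ and any path from $\tau(w)$ to $\sigma(w)$. This shows that $\cV^\circ$ is nonempty.

Let $w_0,w_1\in\cV^\circ$. Since $\cW$ is connected, there is a path $w_\lambda$, $0\leq\lambda\leq1$, joining them in $\cW$. The paths $\sigma(w_\lambda)$ and $\tau(w_\lambda)$ have the same endpoints. By Proposition \ref{braids}, after inserting a loop at $w_0$ we may assume that they are homotopic relative to their endpoints. We may also prescribe their common homotopy class.

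The homotopy is a continuous family of paths $\gamma_\lambda$ from $\tau(w_\lambda)$ to $\sigma(w_\lambda)$, with $\gamma_0$ and $\gamma_1$ constant. By Proposition \ref{correction},
$$\lambda\mapsto\Gamma_\lambda(\infty)$$
is a path in $\cV^\circ$ from $w_0$ to $w_1$. It is homotopic in $\cW$ to the path $w_\lambda$, relative to its endpoints. So $\cV^\circ$ is connected. Taking $w_0=w_1$ shows that every pure braid is traced by a loop in $\cV^\circ$.

By Lemma \ref{smooth}, $\cV^\circ$ is a complex manifold, and a connected nonsingular variety is irreducible. By Lemma \ref{dense}, $\cV^\circ$ is Zariski dense in $\cV$. Hence $\cV$ is irreducible of dimension $r$. \qed

\medskip
Corollary \ref{cycles} is the case where $F$ has $m$ cycles, each carrying one point of multiplicity one, and there are $d-1-m$ free points of multiplicity one.

\subsection{Proof of Corollary \ref{rational}.}
Let $f=P/Q\in\Rat_d$ have a critical point at $0$. Then $(P'(0),Q'(0))=\mu\,(P(0),Q(0))$ for some $\mu\in\C$. Conjugation by $z\mapsto z/(1+tz)$ replaces $\mu$ by $\mu+d\cdot t$, so we may assume that $\mu=0$. In homogeneous coordinates, $f$ is then given by
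$$P=\sum_{j\neq1}a_jz^jw^{d-j},\qquad Q=\sum_{j\neq1}b_jz^jw^{d-j}.$$
It suffices to show that the set of such coprime pairs $(P,Q)$ for which $0$ has exact period $n$ is irreducible, since $\Per_n(0)$ is obtained from it by conjugation.

Let $G$ be the first coordinate of the $n$th iterate of $(P,Q)$ at $(0,1)$. It is a homogeneous polynomial in the coefficients. Attracting cycles persist under perturbation, so the exact period of $0$ is locally constant on the coprime part of $\{G=0\}$. Each irreducible factor of $G$ which vanishes at some coprime pair therefore has a well-defined period. We must show that only one factor has period $n$.

Restrict to polynomials by putting $Q=w^d$. Then $G$ becomes $g=f^n(0)$, a polynomial in the $a_j$. It is not divisible by $a_d$, since it equals $a_0$ when the other coefficients vanish. So each irreducible factor of $g$ vanishes at some polynomial of degree $d$, and has a period. By Corollary \ref{cycles} with $m=1$, exactly one factor $\Phi$ of $g$ has period $n$.

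This factor is simple, by Gleason's argument. On the line $z^d+c$, the polynomial $g$ is monic in $c$ with integer coefficients, and its derivative is congruent to $1$ modulo $d$. So its $d^{n-1}$ roots are simple. Fewer than $d^{n-1}$ of them have period less than $n$, so $\Phi$ vanishes at one of these simple roots.

Now let $G_1$ be an irreducible factor of $G$ of period $n$. It is homogeneous. When $Q=0$, the polynomial $G$ reduces to a nonzero monomial in $a_0$ and $a_d$, so $G_1(P,0)\neq0$. Hence $G_1(P,w^d)$ has the same degree as $G_1$, and it is a nonconstant factor of $g$. Its irreducible factors have period $n$, so it is divisible by $\Phi$. Two distinct factors of $G$ of period $n$ would therefore make $g$ divisible by $\Phi^2$, a contradiction. \qed

\subsection{Proof of Theorem \ref{def}.}
Conjugate $f$ so that it lies in $\cP_d$, and let $\cW=\cW(f)$ be as in \S\ref{polynomial models}. Let $\mathcal C$ be the universal cover of $\Conf_A$. Let $\tilde\sigma,\tilde\tau:\cW\to\mathcal C$ be lifts of $\sigma$ and $\tau$ which agree at the base point, and put
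$$\mathcal D=\{\tilde\sigma=\tilde\tau\}.$$
This set is open and closed in $\Fix(\cW)$, so it is a manifold by Lemma \ref{smooth}.

We first identify $\mathcal D$ with $\Def_A^B(f)$. The universal cover of the affine group consists of pairs $(\alpha,c)\in\C^2$, acting on the plane by $z\mapsto e^\alpha z+c$. It acts freely on $\cW$ and on $\mathcal C$, and the quotients are the two Teichm\"uller spaces. The element $(\alpha,c)$ replaces the polynomial of a model by $e^\alpha p(e^{-\alpha/d}z)+c$. Hence
$$\tilde\tau((\alpha,c)w)=(\alpha,c)\,\tilde\tau(w),\qquad\tilde\sigma((\alpha,c)w)=(\alpha/d,0)\,\tilde\sigma(w).$$
The induced maps on Teichm\"uller spaces are the forgetful map and the pullback map. So $w$ lies over $\Def_A^B(f)$ exactly when $\tilde\sigma(w)=(\alpha_0,c_0)\tilde\tau(w)$ for some $(\alpha_0,c_0)$. In that case, $(\alpha,c)w$ belongs to $\mathcal D$ if and only if
$$\alpha=\alpha/d+\alpha_0,\qquad c=e^{\alpha/d}c_0.$$
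These equations have a unique solution, which depends continuously on $w$. Therefore $\mathcal D$ projects homeomorphically onto $\Def_A^B(f)$.

Now consider a map from a sphere $S^k$, $k\geq0$, into $\mathcal D$. Since $\cW$ is contractible, it extends to a family $w_\lambda\in\cW$ parameterized by the closed ball. Since $\mathcal C$ is contractible, there is a continuous family of paths in $\mathcal C$ from $\tilde\tau(w_\lambda)$ to $\tilde\sigma(w_\lambda)$ which are constant for $\lambda\in S^k$. Apply Proposition \ref{correction} to their projections.

By the first relation in (\ref{shadow}), $\tilde\tau\Gamma_\lambda(1)=\tilde\sigma\Gamma_\lambda(0)$. By the second relation and uniqueness of path lifting, $\tilde\tau\Gamma_\lambda(t+1)=\tilde\sigma\Gamma_\lambda(t)$ for all $t\geq0$. Hence $\Gamma_\lambda(\infty)\in\mathcal D$, and $\lambda\mapsto\Gamma_\lambda(\infty)$ extends the given map over the ball. So $\mathcal D$ is a connected manifold with trivial homotopy groups, and it is contractible. \qed

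\medskip
When $f$ comes from a point of $\cV^\circ$ and $|A|\geq2$, the manifold $\mathcal D$ is a covering space of $\cV^\circ$. So the two theorems together show that $\cV^\circ$ is an Eilenberg--MacLane space whose universal cover is Epstein's deformation space.

\end{document}
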